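\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\xx}{{\bf x}}
\newcommand{\ww}{{\bf w}}
\newcommand{\bb}{{\bf b}}
\renewcommand{\aa}{{\bf a}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\defeq}{\mathrel{\mathop:}=}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{cmt}{Comment}

\begin{document}

\title{The Limits of Sub-Sampled Newton Methods:\\ Logistic Regression and Linear Programming Need $p^{1/2-o(1)}$ Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Newton-type methods for fitting $p$ parameters to $n\gg p$ observations repeatedly compress the data into a small summary, such as a gradient, a sub-sampled Hessian or a sketch. Their local rates can be independent of the problem, but their global guarantees grow polynomially with the conditioning or the dimension. We prove that this is unavoidable. Consider any randomized algorithm that reads the data in passes, has unlimited computing power, and carries at most $n/p^{6}$ bits from one observation to the next. For $n$ polynomial in $p$, it needs $p^{1/2-o(1)}$ passes to solve regularized logistic regression, to find a separating hyperplane, or to solve a linear program. This holds at inverse-polynomial accuracy, with polynomially bounded data and condition number, and with the observations in random order.

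For linear programming, the bound matches the $\tilde{\mathcal O}(\sqrt p)$ iteration count of the Lee--Sidford interior point method up to a factor $p^{o(1)}$. For logistic regression with a solution of norm at most $R\le p^{3/4}$, we obtain $R^{2/3}p^{-o(1)}$ passes, which matches accelerated trust-region Newton methods. For exact linear programming we obtain $p^{1-o(1)}$ passes, which matches Clarkson's sampling algorithm. The results are unconditional and use no black-box oracle. They follow from an explicit system of linear inequalities in $K^{2+o(1)}$ variables whose approximate solutions reveal the end of a hidden path of length $K$.
\end{abstract}

\section{Introduction}
\label{sec:intro}
Fitting a model to data usually leads to a problem of the form
\begin{equation}
\min_{\xx\in\mathbb R^p}F(\xx)=\frac1n\sum_{i=1}^n f_i(\xx),
\label{obj}
\end{equation}
with one convex term per observation. When $n\gg p$, the expensive operation is reading the data. For least squares, a single reading is enough. Roosta-Khorasani and Mahoney~\cite{ssn1,ssn2} asked how much of this efficiency extends to other losses, and analyzed Newton's method with sub-sampled Hessians and gradients. They obtained local rates that do not depend on the problem. Their global rates depend polynomially on the condition number, which they identified as a main weakness of their bounds.

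This leaves open whether a better analysis, a better sampling scheme or a different method could converge globally after a few readings of the data. We show that none can, already for the logistic regression problem studied in~\cite{ssn1}. The same construction determines the number of passes needed for linear programming, up to a factor $p^{o(1)}$.

Section~\ref{sec:background} gives the background, and Section~\ref{sec:notation} defines the class of algorithms. Sections~\ref{sec:contrib} and~\ref{sec:related} describe our contributions and earlier work. The hard instances are built in Section~\ref{sec:hard}, and the lower bounds are stated in Section~\ref{sec:bounds}. Section~\ref{sec:examples} applies them to specific models and methods, and Section~\ref{sec:conclusion} concludes. The appendix contains the proofs.

\subsection{General Background}
\label{sec:background}
A sub-sampled Newton method draws a collection $\mathcal S$ of indices and moves from $\xx$ to
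\begin{equation}
\xx^{+}=\xx-\alpha\Big[\frac1{|\mathcal S|}\sum_{i\in\mathcal S}\nabla^2f_i(\xx)\Big]^{-1}\nabla F(\xx),
\label{ssn}
\end{equation}
with $\alpha$ chosen by line search. The global guarantee in~\cite{ssn1} is a contraction of the objective gap by $1-\Omega(1/(\kappa\tilde\kappa))$ per iteration, where $\kappa$ and $\tilde\kappa$ are condition numbers of $F$ and of the sample.

Two other second-order approaches have much better guarantees. For logistic regression with covariates of norm at most one and a solution of norm at most $R$, the accelerated method of Carmon et al.~\cite{ball} solves $\tilde{\mathcal O}(R^{2/3})$ Newton systems. For linear programs with $p$ variables, the interior point method of Lee and Sidford~\cite{ls} reaches accuracy $\epsilon$ in $\tilde{\mathcal O}(\sqrt p\ln(1/\epsilon))$ iterations. In all three cases, an iteration consists of a few passes over the data, each of which accumulates about $p^2$ numbers.

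A lower bound that explains these guarantees should meet four requirements.
\begin{enumerate}[(R.1)]
\item It should concern an explicit problem. An algorithm for logistic regression sees each observation in full, so nothing can be hidden inside a function $f_i$.
\item It should allow any step rule, sampling distribution, sketch or barrier. Some restriction is needed, since an algorithm that stores all the data finishes in one pass. We restrict only the size of the summary.
\item It should hold at moderate accuracy and conditioning, so that logarithmic factors such as $\ln(1/\epsilon)$ cannot account for it.
\item It should match the best known algorithms.
\end{enumerate}

\subsection{Notation and Assumptions}
\label{sec:notation}
Vectors are bold, $\|\cdot\|$ is the Euclidean norm, $(a)_+=\max\{a,0\}$, and $\FF_q$ is the field with $q$ elements. The notation $\tilde{\mathcal O}$ hides polylogarithmic factors.

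An input consists of $n$ \emph{rows}, each an observation or a linear inequality. The rows are shuffled once, uniformly at random. An algorithm with \emph{$T$ passes and $M$ bits of memory} scans the shuffled list $T$ times. Besides its memory, it has a random string of unlimited length, which it can always read. It may also keep with each row a \emph{record} of unlimited size, initially empty, which is accessible only while that row is being read. At each row, it replaces the memory and the record by an arbitrary function of the row, its position, the pass number, the memory, the record and the random string. The output is a function of the final memory and the random string.

The algorithm \emph{solves} a problem if, on every valid input, it is correct with probability at least $2/3$ over the shuffle and the random string. A lower bound in this model also applies to algorithms that must work for every order of the rows.

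Throughout, we assume
\begin{equation}
p\ge2,\qquad 1\le M\le n/p^{6},
\label{memory}
\end{equation}
and we write
\begin{equation}
\Gamma\defeq\exp\big(C\sqrt{\ln p\cdot\ln\ln n}\big),\qquad
\Phi(R)\defeq\min\big\{R^{2/3},\ \sqrt{p\ln R},\ p\big\},
\label{Gamma}
\end{equation}
where $C$ is a sufficiently large absolute constant. Note that $\Gamma=p^{o(1)}$ whenever $\ln n\le p^{o(1)}$, and in particular when $n$ is polynomial in $p$.

\subsection{Contributions}
\label{sec:contrib}
\begin{enumerate}[(1)]
\item Theorem~\ref{thm:lp} shows that deciding feasibility of linear inequalities with small integer coefficients, to tolerance $2^{-\Lambda}/p$, takes about $\sqrt{p\Lambda}/\Gamma$ passes or more, for $1\le\Lambda\le p$. Hence the exponent $1/2$ of interior point methods is optimal at polynomial accuracy, and the exponent $1$ of Clarkson's algorithm is optimal for exact solutions.
\item Theorems~\ref{thm:sep} and~\ref{thm:glm} give the lower bound $\Phi(R)/\Gamma$ for separating data with margin $1/R$ and for regularized logistic regression. Thus the exponent $2/3$ in~\cite{ball} is optimal for logistic regression itself. Moreover, no method in our class has a global linear rate better than $1-p^{-1/2+o(1)}$ per pass (Corollary~\ref{cor:rate}).
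\item The main new tool is a way to propagate a signal along a hidden path by linear inequalities. A direct construction needs about $K^3$ variables for a path of length $K$. Ours needs $K^{2+o(1)}$ (Lemmas~\ref{lem:complete} and~\ref{lem:sound}).
\end{enumerate}

\subsection{Related Work}
\label{sec:related}
Sub-sampled and sketched Newton methods are studied in~\cite{byrd,em,pw,ssn1,ssn2}, among many others. Counting passes over a large matrix is standard in randomized linear algebra~\cite{dkm}. Arjevani and Shamir~\cite{as} gave a lower bound aimed at these methods. Their instances are quadratic, so they must restrict the linear algebra that an algorithm may perform, and the full Newton step is excluded. Oracle lower bounds for finite sums are given in~\cite{ws} for first-order methods, and in~\cite{tk,zclz} for second-order methods under span or support restrictions. They do not apply to algorithms that read and summarize the data freely.

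For black-box convex functions, Nemirovski~\cite{nem} proved that $\tilde\Omega(p^{1/3})$ rounds of parallel queries are needed, and Bubeck et al.~\cite{bjlls} improved this to $\tilde\Omega(\sqrt p)$. The exponent $2/3$ is also known to be optimal for a black-box ball oracle~\cite{ball}. Our chain of inequalities is inspired by these constructions. Their proofs rely on the oracle revealing only local information about a specially designed function, so they do not meet (R.1). Lower bounds for interior point methods on explicit linear programs, such as~\cite{dnt,agv}, concern methods that follow a central path.

The closest work is on streaming algorithms. Liu et al.~\cite{lszzz} solve linear programs in $\tilde{\mathcal O}(\sqrt p\ln(1/\epsilon))$ passes with $\tilde{\mathcal O}(p^2)$ words of memory. Assadi, Karpov and Zhang~\cite{akz} adapt Clarkson's algorithm~\cite{clarkson} to solve them exactly in $\mathcal O(ps)$ passes with $n^{1/s}\,\mathrm{poly}(p,\ln n)$ words. The lower bounds in~\cite{gm,akz} are in fixed dimension and give at most a logarithmic number of passes. Assadi, Chen and Khanna~\cite{ack} prove a polynomial pass lower bound for minimum $s$--$t$ cut, a special linear program, using capacities that are exponential in the number of passes. One-pass lower bounds for linear separation and logistic regression appear in~\cite{dks,mssw}, and total communication is studied in~\cite{vww}. We know of no earlier bound that meets (R.1)--(R.4).

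We use two established ideas. The hardness of pointer chasing, and its proof by entropy, go back to Nisan and Wigderson~\cite{nw93}; see also~\cite{yeh}, and~\cite{ccm} for randomly ordered inputs. We need a version with a planted path, which we prove in full. The use of low-degree polynomials to obtain sets with small intersections is classical~\cite{nw94}.

\section{Hiding a Path in Linear Inequalities}
\label{sec:hard}
Take a layered set of nodes in which each node $v$ points to a node $\pi(v)$ of the next layer. Following the pointers for $K$ steps takes on the order of $K$ passes. The inequalities $e_{\pi(v)}\ge e_v$ force a signal $e$ to follow the pointers, but they need one variable per node.

To save variables, we let all nodes of a layer share a \emph{cell} of $q^2$ variables, and read $e_v$ as a linear fingerprint of that cell. Fingerprints of different nodes interfere by roughly $1/q$. Each inequality must therefore tolerate a loss of roughly $1/q$ times the \emph{stray mass}, which is the mass in the cell that does not belong to the signal. Lost signal can become stray mass in the next layer, so errors grow by a factor of about $1+1/q$ per step. This forces $q\approx K$, and hence $K^3$ variables.

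We do better by giving each layer many small cells and arranging the layers as the vertices of a tree. The node visited at a vertex selects, through an error-correcting code, the cells to be used at its children. One additional inequality then limits the total stray mass in these cells. As a result, the loss grows with the height of the tree and not with its size.

\subsection{The Hidden Path}
Let $k=\lceil\log_2n\rceil$. Choose integers $h\ge0$ and $J\ge1$ and powers of two $r$ and $q$, and put $B=r^h$. We require
\begin{equation}
k\le r,\qquad r(4k)^{h+1}\le q,\qquad 4JB^2q^2\le p.
\label{params}
\end{equation}
Take $J$ complete $r$-ary trees of height $h$. The children of a vertex $\omega$ are denoted by $\omega t$, for $t\in\FF_r$. List the vertices as $\omega_0,\ldots,\omega_{K-1}$, one tree after another, each in depth-first preorder. Then $JB\le K\le2JB$. Put $N=\lfloor n/(5KB)\rfloor$. Since $KB\le p/(2q^2)$, Assumption~\eqref{memory} gives $n\ge3500K^6B^2M$, and so
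\begin{equation}
N\ge700K^5BM.
\label{Nlarge}
\end{equation}

\paragraph{Labels, cells and nodes.}
Fix a set $U$ of $N\le2^k$ polynomials over $\FF_2$ of degree less than $k$, called \emph{labels}. A label can be evaluated on both $\FF_r$ and $\FF_q$. Two distinct labels agree at fewer than $k$ points of either field.

A \emph{cell} of a vertex $\omega$ of depth $d$ is a pair $P=(\omega,a)$ with $a\in\FF_r^{d}$. Thus a root has one cell, and every vertex has at most $B$. If $\omega$ is not a leaf and $t,b\in\FF_r$, we write $P[t,b]$ for the cell $(\omega t,(a,b))$.

For $j<K$, the layer $V_j$ consists of the \emph{nodes} $(P,u)$, where $P$ is a cell of $\omega_j$ and $u\in U$. The last layer is $V_K=\{0,1\}$.

\paragraph{The path and the pointers.}
Fix $u_0\in U$. Draw $u_1,\ldots,u_{K-1}\in U$ and $v_K\in\{0,1\}$ independently and uniformly. If $\omega_j$ is a root, let $P_j$ be its only cell. If $\omega_j=\omega_it$, let
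\begin{equation}
P_j=P_i[t,u_i(t)].
\label{cells}
\end{equation}
The \emph{path} is $v_0,\ldots,v_K$, where $v_j=(P_j,u_j)$ for $j<K$. Set $\pi(v_j)=v_{j+1}$. For every other node $v\in V_j$, draw $\pi(v)\in V_{j+1}$ independently and uniformly.

\subsection{The Inequalities}
Each cell $P$ has a \emph{mass} variable $m_P$ and $q^2$ variables $y_P(t,b)$, with $t,b\in\FF_q$. There is one further variable $z$. The \emph{signal} at a node $v=(P,u)$ is
\[
e(v)\defeq\frac1q\sum_{t\in\FF_q}y_P\big(t,u(t)\big).
\]
On the last layer we put $e(1)=z$ and $e(0)=1-z$. Let $\beta=2k/q$. For every node $v=(P,u)$, we impose
\begin{subequations}
\label{system}
\begin{align}
e(v)&\le m_P,\label{c:mass}\\
e(\pi(v))&\ge e(v)-\beta\big(m_P-e(v)\big),\label{c:link}\\
\sum_{t\in\FF_r}m_{P[t,u(t)]}&\le r\,e(v)+k\big(m_P-e(v)\big),\label{c:budget}
\end{align}
where~\eqref{c:budget} is omitted for cells of leaves. We also impose
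\begin{equation}
e(v_0)\ge1,\qquad m_P\le1\quad\text{for each root cell }P.\label{c:start}
\end{equation}
\end{subequations}
There are at most $KB(q^2+1)+1\le p-1$ variables and at most $3KBN+J+1\le n-1$ inequalities. Only the inequalities~\eqref{c:link} are random, and each depends on a single pointer.

\begin{lemma}[Feasibility]
\label{lem:complete}
System~\eqref{system} has a solution with entries in $\{0,1\}$, with at most $K(q+1)+1$ nonzero entries, and with $z=v_K$.
\end{lemma}

\begin{lemma}[Approximate Solutions Reveal the End of the Path]
\label{lem:sound}
Let
\begin{equation}
\delta\defeq\frac{2^{-J}}{12J(4r)^h}.
\label{delta}
\end{equation}
Every real point that violates no inequality of~\eqref{system} by more than $\delta$ satisfies $e(v_K)\ge2/3$. That is, $z\ge2/3$ if $v_K=1$, and $z\le1/3$ if $v_K=0$.
\end{lemma}

\subsection{The Cost of Following the Path}
Rule~\eqref{cells} makes the pointers dependent, so the usual pointer chasing bounds do not apply directly. The next lemma shows that neither this dependence nor the random order helps an algorithm.

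\begin{lemma}[Planted Pointer Chasing]
\label{lem:chase}
Consider an input of $n$ rows in which each node $v$ has one row that is determined by $\pi(v)$, and all other rows are fixed. Suppose that an algorithm with $T$ passes and $M$ bits of memory outputs $v_K$ with probability at least $2/3$ over the pointers, the shuffle and its random string. Then $T\ge\lfloor K/20\rfloor$.
\end{lemma}

\section{Global Lower Bounds}
\label{sec:bounds}
The parameters in~\eqref{params} can be chosen so that $q\le\Gamma$, while $K$ is within a factor $\Gamma$ of $\sqrt{pJ}$. The three lemmas then give the following results.

\subsection{Linear Programming}
\begin{theorem}[Pass Complexity of Linear Programming]
\label{thm:lp}
Let Assumption~\eqref{memory} hold, let $1\le\Lambda\le p$ be an integer, and put $\epsilon=2^{-\Lambda}/p$. Consider systems $A\xx\ge\bb$ of $n$ inequalities in $p$ variables, with integer data of absolute value at most $p^2$. Any algorithm with $M$ bits of memory that distinguishes between the cases
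\begin{enumerate}[(i)]
\item some $\xx\in\{0,1\}^p$ satisfies $A\xx\ge\bb$, and
\item no $\xx\in\mathbb R^p$ satisfies $A\xx\ge\bb-\epsilon\mathbf 1$,
\end{enumerate}
makes at least $\lfloor\sqrt{p\Lambda}/\Gamma\rfloor$ passes.
\end{theorem}

\begin{cmt}
Let $n$ be a sufficiently large power of $p$. For $\Lambda=1$, the tolerance is $1/(2p)$ and the bound is $p^{1/2-o(1)}$, against $\tilde{\mathcal O}(\sqrt p)$ passes in~\cite{lszzz}. For $\Lambda=p$, the bound is $p^{1-o(1)}$, against $\mathcal O(p)$ passes in~\cite{akz}. Here and below, the quoted upper bounds count memory in words, whereas~\eqref{memory} counts bits. Taking $n$ larger accommodates any polynomial word length.
\end{cmt}

\subsection{Classification and Generalized Linear Models}
We absorb the class labels into the covariates, so that $\xx$ classifies row $i$ correctly when $\aa_i^T\xx>0$.

\begin{theorem}[Pass Complexity of Linear Separation]
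\label{thm:sep}
Let Assumption~\eqref{memory} hold and let $R\ge2$. Consider rows $\aa_1,\ldots,\aa_n\in\mathbb Q^p$ with $\|\aa_i\|\le1$, such that some unit vector $\ww$ satisfies $\aa_i^T\ww\ge1/R$ for all $i$. Any algorithm with $M$ bits of memory that finds $\xx$ with $\aa_i^T\xx>0$ for all $i$ makes at least $\lfloor\Phi(R)/\Gamma\rfloor$ passes.
\end{theorem}

Next, let $\ell:\mathbb R\to[0,\infty)$ be a convex loss such that
\begin{equation}
\ell(\xi)\ge\ln2\quad\text{for }\xi\le0,\qquad \ell(\xi)\le\exp(-\xi)\quad\text{for }\xi\ge1.
\label{loss}
\end{equation}
The logistic loss $\ell(\xi)=\ln(1+\exp(-\xi))$ is the main example. Consider~\eqref{obj} with
\begin{equation}
f_i(\xx)=\ell(\aa_i^T\xx)+\frac\lambda2\|\xx\|^2,\qquad \|\aa_i\|\le1,\qquad\lambda=\frac1{nR^2},
\label{glm}
\end{equation}
and let $\xx^*$ be the minimizer.

\begin{theorem}[Pass Complexity of Generalized Linear Models]
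\label{thm:glm}
Let Assumptions~\eqref{memory} and~\eqref{loss} hold and let $R\ge2$. Consider the problems~\eqref{glm} with $\|\xx^*\|\le R$. Any algorithm with $M$ bits of memory that finds $\xx$ with
\[
F(\xx)-F(\xx^*)\le\frac1{3n}
\]
makes at least $\lfloor\Phi(R)/\Gamma\rfloor$ passes.
\end{theorem}

\begin{cmt}
For $3\le R\le p^{3/4}$, we have $\Phi(R)=R^{2/3}$. The method of~\cite{ball} solves logistic regression with $\tilde{\mathcal O}(R^{2/3})$ gradient and Hessian evaluations, and each takes one pass. So Theorem~\ref{thm:glm} is tight in this range up to a factor $p^{o(1)}$, when $n$ is a sufficiently large power of $p$. The required accuracy is of the same order as the contribution to $F$ of one observation on the decision boundary.
\end{cmt}

\begin{corollary}[No Problem-Independent Global Rate]
\label{cor:rate}
Fix an integer $c\ge1$, and let $n=p^{c+6}$ and $R=p^{3/4}$. Suppose that a method uses $p^c$ bits of memory and $\mathcal O(1)$ passes per iteration. Suppose also that, for some $0<\rho\le1$, its iterates satisfy
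\[
\Ex\big[F(\xx^{(t)})-F(\xx^*)\big]\le(1-\rho)^t\big(F(\mathbf 0)-F(\xx^*)\big),\qquad t=1,2,\ldots,
\]
on every logistic regression problem~\eqref{glm} with $\|\xx^*\|\le R$. Then $\rho\le p^{-1/2+o(1)}$.
\end{corollary}

\section{Examples}
\label{sec:examples}
\subsection{Models}
Three generalized linear models are considered in~\cite{ssn1}. Ridge regression is solved in one pass by forming the normal equations. Logistic regression satisfies~\eqref{loss}. So does Poisson regression with zero counts and covariates $-\aa_i$, whose loss is $\exp(-\xi)$. The hinge and squared hinge losses satisfy~\eqref{loss} as well.

For the logistic loss, each $f_i$ in~\eqref{glm} has a $1$-Lipschitz Hessian with eigenvalues in $[\lambda,\lambda+1/4]$. The hard instances therefore satisfy all the assumptions of~\cite{ssn1}, with condition numbers at most $1+nR^2/4$. A problem-independent local rate reaches the accuracy of Theorem~\ref{thm:glm} in logarithmically many iterations. Hence the phase that precedes such a rate must be polynomially long in the worst case.

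\subsection{Methods}
The following methods belong to the class of Section~\ref{sec:notation} when they are run in finite precision.
\begin{enumerate}[(i)]
\item \emph{Newton-type methods.} One pass accumulates a gradient and a full, sub-sampled or sketched Hessian, for any sample size. A second pass evaluates $F$ at a list of trial step sizes. So an iteration of~\eqref{ssn} takes two passes. Regularization, trust regions, momentum and quasi-Newton updates need no further access to the data.
\item \emph{Interior point and reweighting methods.} Vectors of length $n$, such as slacks, weights and dual variables, are kept in the records. Each of the following then takes $\mathcal O(1)$ passes and $\mathcal O(p^2)$ words: a product with $A$ or $A^T$, a solve with $A^TDA$ for diagonal $D$, the computation of all leverage scores, an entrywise operation, a sum and a maximum. By Theorem~\ref{thm:lp}, no method solves all linear programs to polynomial accuracy with $p^{1/2-\Omega(1)}\,\mathrm{polylog}(n)$ such operations.
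\item \emph{Sampling and incremental methods.} An algorithm may store any adaptively chosen rows that fit in its memory and solve the reduced problem exactly. It may also update its iterate after every row of a pass.
\end{enumerate}

\section{Conclusion}
\label{sec:conclusion}
The gap between the local and global guarantees of sub-sampled Newton methods cannot be closed by any method that works from small summaries of the data. For tall linear programs, the number of passes is $p^{1/2+o(1)}$ at polynomial accuracy and $p^{1+o(1)}$ for exact solutions. For logistic regression with $R\le p^{3/4}$, it is $R^{2/3}$ up to a factor $p^{o(1)}$.

The results have limits. They require $n\ge p^6M$, and say nothing about nearly square problems. They bound passes, not the running time of algorithms with random access to all the data. The order of the rows is the same in every pass, so an epoch of a stochastic gradient method with fresh sampling does not count as one pass. Finally, for intermediate accuracies there is a gap between our $\sqrt{p\Lambda}/\Gamma$ and the upper bound $\tilde{\mathcal O}(\min\{\sqrt p\,\Lambda,\,p\})$, and we do not know whether $\Gamma$ can be replaced by a polylogarithmic factor.

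\begin{thebibliography}{99}
\small
\bibitem{agv} X.~Allamigeon, S.~Gaubert and N.~Vandame. No self-concordant barrier interior point method is strongly polynomial. STOC, 2022.
\bibitem{as} Y.~Arjevani and O.~Shamir. Oracle complexity of second-order methods for finite-sum problems. ICML, 2017.
\bibitem{ack} S.~Assadi, Y.~Chen and S.~Khanna. Polynomial pass lower bounds for graph streaming algorithms. STOC, 2019.
\bibitem{akz} S.~Assadi, N.~Karpov and Q.~Zhang. Distributed and streaming linear programming in low dimensions. PODS, 2019.
\bibitem{bjlls} S.~Bubeck, Q.~Jiang, Y.~T. Lee, Y.~Li and A.~Sidford. Complexity of highly parallel non-smooth convex optimization. NeurIPS, 2019.
\bibitem{byrd} R.~H. Byrd, G.~M. Chin, W.~Neveitt and J.~Nocedal. On the use of stochastic Hessian information in optimization methods for machine learning. \emph{SIAM J. Optim.} 21, 2011.
\bibitem{ball} Y.~Carmon, A.~Jambulapati, Q.~Jiang, Y.~Jin, Y.~T. Lee, A.~Sidford and K.~Tian. Acceleration with a ball optimization oracle. NeurIPS, 2020.
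\bibitem{ccm} A.~Chakrabarti, G.~Cormode and A.~McGregor. Robust lower bounds for communication and stream computation. STOC, 2008.
\bibitem{clarkson} K.~L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{J. ACM} 42, 1995.
\bibitem{dks} Y.~Dagan, G.~Kur and O.~Shamir. Space lower bounds for linear prediction in the streaming model. COLT, 2019.
\bibitem{dnt} A.~Deza, E.~Nematollahi and T.~Terlaky. How good are interior point methods? Klee--Minty cubes tighten iteration-complexity bounds. \emph{Math. Program.} 113, 2008.
\bibitem{dkm} P.~Drineas, R.~Kannan and M.~W. Mahoney. Fast Monte Carlo algorithms for matrices I: Approximating matrix multiplication. \emph{SIAM J. Comput.} 36, 2006.
\bibitem{em} M.~A. Erdogdu and A.~Montanari. Convergence rates of sub-sampled Newton methods. NeurIPS, 2015.
\bibitem{gm} S.~Guha and A.~McGregor. Tight lower bounds for multi-pass stream computation via pass elimination. ICALP, 2008.
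\bibitem{ls} Y.~T. Lee and A.~Sidford. Path finding methods for linear programming: Solving linear programs in $\tilde O(\sqrt{\mathrm{rank}})$ iterations and faster algorithms for maximum flow. FOCS, 2014.
\bibitem{lszzz} S.~C. Liu, Z.~Song, H.~Zhang, L.~Zhang and T.~Zhou. Space-efficient interior point method, with applications to linear programming and maximum weight bipartite matching. ICALP, 2023.
\bibitem{mssw} A.~Munteanu, C.~Schwiegelshohn, C.~Sohler and D.~P. Woodruff. On coresets for logistic regression. NeurIPS, 2018.
\bibitem{nem} A.~Nemirovski. On parallel complexity of nonsmooth convex optimization. \emph{J. Complexity} 10, 1994.
\bibitem{nw93} N.~Nisan and A.~Wigderson. Rounds in communication complexity revisited. \emph{SIAM J. Comput.} 22, 1993.
\bibitem{nw94} N.~Nisan and A.~Wigderson. Hardness vs randomness. \emph{J. Comput. System Sci.} 49, 1994.
\bibitem{pw} M.~Pilanci and M.~J. Wainwright. Newton sketch: A near linear-time optimization algorithm with linear-quadratic convergence. \emph{SIAM J. Optim.} 27, 2017.
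\bibitem{ssn1} F.~Roosta-Khorasani and M.~W. Mahoney. Sub-sampled Newton methods I: Globally convergent algorithms. arXiv:1601.04737, 2016.
\bibitem{ssn2} F.~Roosta-Khorasani and M.~W. Mahoney. Sub-sampled Newton methods II: Local convergence rates. arXiv:1601.04738, 2016.
\bibitem{tk} A.~Tsedenov and D.~Kovalev. An optimal second-order algorithm for finite-sum optimization under average smoothness and convexity. arXiv:2610.10495, 2026.
\bibitem{vww} S.~S. Vempala, R.~Wang and D.~P. Woodruff. The communication complexity of optimization. SODA, 2020.
\bibitem{ws} B.~Woodworth and N.~Srebro. Tight complexity bounds for optimizing composite objectives. NeurIPS, 2016.
\bibitem{yeh} A.~Yehudayoff. Pointer chasing via triangular discrimination. \emph{Combin. Probab. Comput.} 29, 2020.
\bibitem{zclz} X.~Zhang, L.~Chen, Z.~Li and J.~Zhang. Near-optimal second-order convex finite-sum optimization under individual smoothness. arXiv:2610.42040, 2026.
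\end{thebibliography}

\appendix
\section{Proofs}

\subsection{Proofs of Section~\ref{sec:hard}}

\begin{proof}[Proof of Lemma~\ref{lem:complete}]
For each $j<K$, set $m_{P_j}=1$ and $y_{P_j}(t,u_j(t))=1$ for all $t\in\FF_q$. Set $z=v_K$, and set all other variables to zero. Every signal is then nonnegative, and $e(v_j)=1$ for $0\le j\le K$. So~\eqref{c:start} holds. We check the other inequalities for a node $v=(P,u)$ in three cases.

\emph{The cell $P$ is not one of the $P_j$.} Then $m_P=e(v)=0$, so~\eqref{c:mass} and~\eqref{c:link} hold. A cell $P[t,b]$ determines $P$, so by~\eqref{cells} it is not one of the $P_j$ either. Both sides of~\eqref{c:budget} are zero.

\emph{The node is $v_j$.} Then $m_P=e(v)=e(\pi(v))=1$, and each of the $r$ cells in~\eqref{c:budget} has mass one. All three inequalities hold with equality.

\emph{We have $P=P_j$ and $u\ne u_j$.} Then $m_P=1$. Since $u$ and $u_j$ agree at fewer than $k$ points of $\FF_q$, we have $0\le e(v)\le k/q$. This gives~\eqref{c:mass}. As $\beta\le1$, the right side of~\eqref{c:link} is at most $(1+\beta)k/q-\beta\le0$. The left side of~\eqref{c:budget} counts the points of $\FF_r$ at which $u$ and $u_j$ agree, so it is less than $k$. The right side is $k+(r-k)e(v)\ge k$.
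\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sound}]
Write $e_j=e(v_j)$ and $m_j=m_{P_j}$. For $j<K$, let
\[
\rho_j\defeq m_j-e_j+\delta .
\]
By~\eqref{c:mass}, $\rho_j\ge0$. Inequality~\eqref{c:link} at $v_j$ gives
\begin{equation}
e_j-e_{j+1}\le\beta\rho_j+\delta .
\label{p:link}
\end{equation}
If $\omega_j$ has children $\omega_{j_1},\ldots,\omega_{j_r}$, then by~\eqref{cells} the cells in~\eqref{c:budget} at $v_j$ are exactly $P_{j_1},\ldots,P_{j_r}$. Hence
\begin{equation}
\sum_{t=1}^r m_{j_t}\le re_j+k(m_j-e_j)+\delta\le re_j+k\rho_j .
\label{p:budget}
\end{equation}

Put $\alpha_i=(4k)^i\beta$ and $\gamma_i=(4r)^i$. By~\eqref{params}, $r\alpha_i\le1/2$ for $0\le i\le h$. We claim that if the subtree rooted at $\omega_j$ has height $i$, and $j'\le K$ is the first index after this subtree, then
\begin{equation}
e_j-e_{j'}\le\alpha_i\rho_j+\gamma_i\delta .
\label{p:claim}
\end{equation}
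For $i=0$, this is~\eqref{p:link}. Suppose that the claim holds for some $i<h$, and let the subtree at $\omega_j$ have height $i+1$. Order the children so that $j+1=j_1<\cdots<j_r$, and put $j_{r+1}=j'$. In preorder, $j_{t+1}$ is the first index after the subtree at $\omega_{j_t}$. Define
\[
D\defeq\beta\rho_j+\delta+\sum_{t=1}^r\big(\alpha_i\rho_{j_t}+\gamma_i\delta\big).
\]
All terms of $D$ are nonnegative. So~\eqref{p:link} and the induction hypothesis give
\[
e_j-e_{j_t}\le D\qquad\text{for }1\le t\le r+1 .
\]
Combining this with~\eqref{p:budget},
\[
\sum_{t=1}^r\rho_{j_t}=\sum_{t=1}^r(m_{j_t}-e_j)+\sum_{t=1}^r(e_j-e_{j_t})+r\delta\le k\rho_j+rD+r\delta .
\]
We substitute this into the definition of $D$ and use $r\alpha_i\le1/2$, to get
\[
D\le(\beta+k\alpha_i)\rho_j+\tfrac12D+\big(\tfrac32+r\gamma_i\big)\delta .
\]
Since $\beta\le k\alpha_i$ and $3\le2r\gamma_i$, it follows that $D\le4k\alpha_i\rho_j+4r\gamma_i\delta$. This proves~\eqref{p:claim} for height $i+1$.

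Number the trees $0,\ldots,J-1$. If $\omega_j$ is the root of tree $s$, put $d_s=1+2\delta-e_j$. Also put $d_J=1+2\delta-e_K$. By~\eqref{c:start}, we have $d_0\le3\delta$, and $0\le\rho_j\le d_s$ at the root of tree $s$. Since $\alpha_h\le1$, inequality~\eqref{p:claim} gives $d_{s+1}\le2d_s+\gamma_h\delta$. Therefore
\[
d_J\le2^J(3+J\gamma_h)\delta\le2^J\cdot4J\gamma_h\delta=\tfrac13,
\]
and $e_K\ge2/3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chase}]
We may assume $K\ge20$. We show that an algorithm with $T\le K/4$ passes errs with probability greater than $1/3$. By averaging over the random string, it suffices to consider a deterministic algorithm. Let $\sigma$ denote the shuffle. Given $\sigma$, the position of every fixed row and of the row of every node is known.

\emph{Step 1: messages.} Cut the shuffled list into $S=5K^2$ consecutive segments of at most $\lceil n/S\rceil$ rows each. A \emph{step} is the reading of one segment, so $T$ passes consist of $ST$ steps. The \emph{message} of a step is the content of the memory at its end. Given $\sigma$, a message is a function of the pointers in the segment being read and of the earlier messages. Indeed, the records in that segment can be recomputed by replaying the earlier visits to it.

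An \emph{assignment} for a segment is a choice of all the pointers that it contains. We write $\mu$ for the uniform distribution on the assignments of a segment. For a sequence $\theta$ of messages, let $X_s(\theta)$ be the set of assignments for segment $s$ with the following property: at every step of $\theta$ that reads $s$, the assignment and the preceding messages of $\theta$ produce the message listed in $\theta$. The run begins with $\theta$ if and only if the assignment of each segment $s$ lies in $X_s(\theta)$. Let $\Theta$ be the full sequence of $ST$ messages.

\emph{Step 2: the order of the path rows.} For $1\le j\le K$, let $s_j$ be the segment that contains the row of $v_{j-1}$. Let $E_j$ be the set of assignments for $s_j$ with $\pi(v_{j-1})=v_j$. Continue the cyclic sequence of steps indefinitely. Put $\tau_0=0$, and let $\tau_j$ be the first step after $\tau_{j-1}$ that reads $s_j$. Define the event
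\[
G\defeq\{s_1,\ldots,s_K\text{ are distinct, and }\tau_K>ST\}.
\]
It depends only on $\sigma$ and $v_0,\ldots,v_{K-1}$.

Two given rows share a segment with probability at most $1/S$. So the $s_j$ are distinct with probability at least $0.9$. If they are, step $\tau_K$ belongs to pass $1+W$, where $W$ is the number of descents in the sequence of positions of the rows of $v_0,\ldots,v_{K-1}$. The relative order of these positions is a uniform permutation, so $W$ has mean $(K-1)/2$ and variance $(K+1)/12$. By Chebyshev's inequality,
\[
\Pr(W<K/4)\le\frac{4(K+1)}{3(K-2)^2}\le0.1 .
\]
Hence $\Pr(G)\ge0.8$.

\emph{Step 3: an experiment in which the path is planted late.} Let $\mathbb P$ be the true joint law of $\sigma$, the path and $\Theta$. Define a second law $\mathbb Q$ as follows. Draw $\sigma$ and the path as before. Give every segment an independent uniform assignment, ignoring the path, and generate the messages by the functions of Step~1. Just before each step $\tau_j\le ST$, replace the assignment of $s_j$ by a uniform element of $X_{s_j}(\theta)\cap E_j$, where $\theta$ lists the messages so far. If this set is empty, keep the old assignment.

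On $G$, the $K$-th replacement never takes place, so $\Theta$ is independent of the uniform bit $v_K$. Thus
\begin{equation}
\mathbb Q(G\text{ and the output differs from }v_K)\ge\tfrac12\Pr(G)\ge0.4 .
\label{p:ideal}
\end{equation}

\emph{Step 4: comparing the two laws.} Let $\Theta_1$ be the empty sequence. For $j\ge2$, let $\Theta_j$ consist of the first $\min\{\tau_{j-1}-1,ST\}$ messages. For an outcome in $G$ of positive $\mathbb Q$-probability, put
\[
Y_j\defeq X_{s_j}(\Theta_j),\qquad L_j\defeq\frac{\mu(E_j\mid Y_j)}{\mu(E_j)} .
\]
The set $Y_j$ contains the initial assignment of $s_j$, so $L_j$ is well defined. Also $L_1=1$. Segment $s_j$ is not read between the end of $\Theta_j$ and step $\tau_j$. So if $\tau_j\le ST$, the $j$-th replacement draws from $Y_j\cap E_j$. Otherwise $X_{s_j}(\Theta)=Y_j$.

Given $\sigma$ and the path, the probability of $\Theta$ under either law is a product with one factor per segment. A segment $s\notin\{s_1,\ldots,s_K\}$ contributes $\mu(X_s(\Theta))$ to both products. For $s_j$, write $X=X_{s_j}(\Theta)\subseteq Y_j$. Its factor under $\mathbb P$ is $\mu(X\mid E_j)$. If $L_j>0$, then in both of the cases above its factor under $\mathbb Q$ is
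\[
\mu(Y_j)\,\mu(X\mid Y_j\cap E_j)=\mu(X\mid E_j)/L_j .
\]
So the $\mathbb P$-probability of the outcome is at least $\prod_jL_j$ times its $\mathbb Q$-probability. This is also true, trivially, if some $L_j$ vanishes. Since $\prod_jL_j\ge1-\sum_j(1-L_j)_+$, inequality~\eqref{p:ideal} gives
\begin{equation}
\mathbb P(\text{the output differs from }v_K)\ge0.4-\sum_{j=2}^K\Ex_{\mathbb Q}\big[\mathbf 1_G(1-L_j)_+\big].
\label{p:compare}
\end{equation}

\emph{Step 5: bounding the error terms.} Fix $j\ge2$. Work under $\mathbb Q$, and condition on $\sigma$ and $v_0,\ldots,v_{j-2}$. This determines $s_1,\ldots,s_{j-1}$ and $\tau_{j-1}$. Only the first $j-2$ replacements can affect $\Theta_j$, so $\Theta_j$ is conditionally independent of $(v_{j-1},v_j)$. The label of $v_{j-1}$ is uniform in $U$. Given the earlier nodes, $v_j$ takes any value with probability at most $B/|V_j|$. Hence, for every $\theta$, $v$ and $w$,
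\begin{equation}
\mathbb Q\big(v_{j-1}=v,\ v_j=w\mid\Theta_j=\theta\big)\le\frac{B}{N|V_j|}.
\label{p:fresh}
\end{equation}

Let $I$ be the set of segments other than $s_1,\ldots,s_{j-1}$, and define
\[
\mathcal D(\theta)\defeq\sum_{s\in I}\ln\frac1{\mu(X_s(\theta))}.
\]
While $\Theta_j$ is generated, the segments in $I$ keep their independent uniform assignments. So $\mathbb Q(\Theta_j=\theta)\le\exp(-\mathcal D(\theta))$. It follows that $\Ex_{\mathbb Q}\mathcal D(\Theta_j)$ is at most the entropy of $\Theta_j$, which is at most $STM\ln2$.

Now fix $\Theta_j=\theta$. Let $V'$ be the set of nodes of $V_{j-1}$ whose rows lie in segments of $I$. For $v\in V'$ with row in segment $s$, and for $w\in V_j$, put
\[
L(v,w)\defeq|V_j|\;\mu\big(\pi(v)=w\mid X_s(\theta)\big).
\]
The relative entropy of $\mu(\cdot\mid X_s(\theta))$ with respect to the product measure $\mu$ is $\ln(1/\mu(X_s(\theta)))$. It is at least the sum of the relative entropies of the marginals. Moreover, $L\ln L-L+1\ge\frac12(1-L)_+^2$ for $L\ge0$. Therefore
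\[
\sum_{v\in V'}\frac1{|V_j|}\sum_{w\in V_j}\big(1-L(v,w)\big)_+^2\le2\mathcal D(\theta).
\]
On $G$, we have $v_{j-1}\in V'$ and $L_j=L(v_{j-1},v_j)$. Using~\eqref{p:fresh}, and then $S=5K^2$, $T\le K/4$ and~\eqref{Nlarge}, we obtain
\[
\Ex_{\mathbb Q}\big[\mathbf 1_G(1-L_j)_+^2\big]\le\frac{2B}{N}\,STM\ln2\le\frac{2.5\ln2}{700K^2}\le\frac1{400K^2}.
\]
By the Cauchy--Schwarz inequality, each term of the sum in~\eqref{p:compare} is at most $1/(20K)$. The error probability is therefore at least $0.35>1/3$.
\end{proof}

\subsection{Proofs of Section~\ref{sec:bounds}}
We first fix $r$ and $q$. If $\ln\ln n>\ln p$, then $\Gamma>p$ and all three theorems are vacuous. So assume otherwise, and put $\eta=\sqrt{\ln p\cdot\ln\ln n}$. Then $\ln(4k)=\mathcal O(\ln\ln n)$ and $\ln\ln n\le\eta$.

Let $r$ be the smallest power of two that is at least $\max\{k,\exp(\eta)\}$, and let $\bar h=\lfloor\ln p/\ln r\rfloor$. Let $q$ be the smallest power of two that is at least $r(4k)^{\bar h+1}$. Since $\bar h\le(\ln p)/\eta$, we have $\ln q=\mathcal O(\eta)$. We choose the constant $C$ in~\eqref{Gamma} so that $\Gamma\ge q^6$. Since $n\ge64$, we also have $q\ge4k^2\ge144$.

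Any pair $(J,h)$ with $4Jr^{2h}q^2\le p$ has $h\le\bar h$, and so satisfies~\eqref{params}. In each instance below, we add unused variables and repeat a fixed row to obtain exactly $p$ variables and $n$ rows.

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
If $p<4q^2$, then $\sqrt{p\Lambda}<\Gamma$ and there is nothing to prove. Otherwise put
\[
J=\min\big\{\Lambda,\lfloor p/(4q^2)\rfloor\big\}\ge\Lambda/(8q^2),
\]
and let $h$ be the largest integer with $4Jr^{2h}q^2\le p$. By maximality, $B>\sqrt{p/J}/(2rq)$. Hence
\begin{equation}
K\ge JB\ge\frac{\sqrt{pJ}}{2q^2}\ge\frac{\sqrt{p\Lambda}}{q^4}.
\label{p:K}
\end{equation}
Since $4^h\le q$, we have $12J(4r)^h\le12JBq\le p$. So $\epsilon\le\delta$.

Add the inequality $z\ge1$ to~\eqref{system}, and multiply every inequality by $q^2$. The data are then integers of absolute value at most $kq^2\le p^2$. If $v_K=1$, Lemma~\ref{lem:complete} puts us in case~(i). Suppose that $v_K=0$. A point that violates no scaled inequality by more than $\epsilon$ would satisfy $z\ge1-\delta>1/3$, and also $z\le1/3$ by Lemma~\ref{lem:sound}. So we are in case~(ii).

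Thus the algorithm computes $v_K$. By Lemma~\ref{lem:chase} and~\eqref{p:K}, it makes at least $\lfloor\sqrt{p\Lambda}/q^5\rfloor$ passes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
We prove the bound $\lfloor\Phi(R)/q^5\rfloor$. Let $(J,h)$ satisfy~\eqref{params}. Introduce a variable $x_0$, multiply the constant terms of~\eqref{system} by it, and write the inequalities as $g_i(\xx)\ge0$ with linear forms $g_i$. The rows $\aa_i$ are the coefficient vectors of the forms
\[
\frac{g_i(\xx)+\delta x_0}{3r}\qquad\text{and}\qquad\frac{x_0}{3r}.
\]
The coefficients of each $g_i$ have absolute values summing to at most $2r$, so $\|\aa_i\|\le1$.

If all these forms are positive at $\xx$, then $x_0>0$, and $\xx/x_0$ violates no inequality of~\eqref{system} by more than $\delta$. By Lemma~\ref{lem:sound}, such an $\xx$ determines $v_K$. By Lemma~\ref{lem:chase}, finding it takes at least $\lfloor K/20\rfloor$ passes.

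It remains to bound the margin. Take the point of Lemma~\ref{lem:complete} with $x_0=1$. Its squared norm is at most $K(q+1)+2\le4JBq$, and every form is at least $\delta/(3r)$ there. Since $4^hr\le q$, the margin is at least
\begin{equation}
\frac{\delta}{6r\sqrt{JBq}}\ge\frac{2^{-J}}{72\,(qJB)^{3/2}} .
\label{p:margin}
\end{equation}

\emph{Case $R\le p^4$.} Put $Z=\min\{R^{2/3},\sqrt p\}$. Since $\ln R\le\ln n\le q$, we have $\Phi(R)\le qZ$. If $Z<28q$, there is nothing to prove. Otherwise take $J=1$ and the largest $h$ with $28qr^h\le Z$. Then $4B^2q^2\le p$. By~\eqref{p:margin}, the margin is at least $(28qB)^{-3/2}\ge1/R$. Finally, $K\ge B>Z/(28qr)\ge\Phi(R)/q^4$.

\emph{Case $R>p^4$.} If $p<4q^2$, there is nothing to prove. Otherwise choose $J$ and $h$ as in the proof of Theorem~\ref{thm:lp}, with $\Lambda=\min\{p,\lfloor\frac12\log_2R\rfloor\}$. Then $2^J\le\sqrt R$. Since $qJB\le p/(4q)$, we also have $72(qJB)^{3/2}\le p^2\le\sqrt R$. So the margin is at least $1/R$. By~\eqref{p:K}, $K\ge\sqrt{p\Lambda}/q^4\ge\Phi(R)/(2q^4)$.

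In both cases, $K/20\ge\Phi(R)/q^5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glm}]
If $R<q^2$, there is nothing to prove. Otherwise put $R'=R/(2\ln(10n))$. Since $2\ln(10n)\le4k\le q$, we have $R'\ge R/q\ge\sqrt R\ge2$. Hence $\Phi(R')\ge\Phi(R)/q$.

Take any input of Theorem~\ref{thm:sep} with margin $1/R'$ and unit vector $\ww$. At the point $R\ww/2$, every $\aa_i^T\xx$ is at least $\ln(10n)$. By~\eqref{loss},
\[
\frac\lambda2\|\xx^*\|^2\le F(\xx^*)\le F(R\ww/2)\le\frac1{10n}+\frac1{8n}<\frac1{4n}.
\]
In particular $\|\xx^*\|\le R$, so the input is valid. If $F(\xx)-F(\xx^*)\le1/(3n)$, then
\[
\sum_{i=1}^n\ell(\aa_i^T\xx)\le nF(\xx)<\frac7{12}<\ln2 .
\]
Every term of this sum is nonnegative, so~\eqref{loss} gives $\aa_i^T\xx>0$ for all $i$. The algorithm therefore solves the separation problem with margin $1/R'$. By the preceding proof, it makes at least $\lfloor\Phi(R')/q^5\rfloor\ge\lfloor\Phi(R)/\Gamma\rfloor$ passes.
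\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rate}]
We have $F(\mathbf 0)-F(\xx^*)\le\ln2<1$. After $t=\lceil\ln(9n)/\rho\rceil$ iterations, the expected gap is at most $1/(9n)$. By Markov's inequality, the gap is then at most $1/(3n)$ with probability at least $2/3$. Assumption~\eqref{memory} holds with $M=p^c$, and $\Phi(R)=\sqrt p$ for large $p$. Theorem~\ref{thm:glm} now gives $t\ge p^{1/2-o(1)}$, and so $\rho\le p^{-1/2+o(1)}$.
\end{proof}

\end{document}
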